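\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{notn}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Fract}{Fract}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ct}{ct}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\T}{\mathcal T}
\newcommand{\D}{\mathcal D}
\newcommand{\That}{\widehat{\mathcal T}}
\newcommand{\sat}{\mathrm{sat}}
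\newcommand{\op}{\mathrm{op}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}

\begin{document}
\title{Birational classification and rigidity of quantum tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, over any field and for any parameters, quantum tori with isomorphic quotient division algebras are isomorphic. We then give a necessary and sufficient condition for every automorphism of the quotient division algebra $\D$ of a quantum torus $\T$ to be the product of an inner automorphism and an automorphism of $\T$. Under this condition, which holds for independent parameters in three or more variables, every endomorphism of $\D$ is an automorphism, and we determine the finite-dimensional bimodules and the skew derivations of $\D$.

We also prove a L\"uroth theorem in any number of variables. For independent parameters over an algebraically closed field, a noncommutative division subalgebra of $\D$ is, up to conjugacy, generated by monomials, or the fixed ring of an inversion in a subalgebra generated by monomials, or of finite index in a subalgebra generated by two monomials.
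\end{abstract}

\maketitle

\section{Introduction}
Let $\K$ be a field and let $Q=(q_{ij})$ be an $n\times n$ matrix over $\K$ with $q_{ii}=1=q_{ij}q_{ji}$ for all $i,j$. The relations $x_ix_j=q_{ij}x_jx_i$ define the \emph{quantum affine space} $\mathcal O_Q(\K^n)$ and, when the $x_i$ are inverted, the \emph{quantum torus} $\T=\mathcal O_Q((\K^*)^n)$. These Noetherian domains have the same quotient division algebra $\D$. We say that the parameters are \emph{independent} if the $q_{ij}$, $i<j$, are multiplicatively independent.

The algebras $\D$ play the part of rational function fields for quantum algebras. By Cauchon \cite{Cau}, the quotient division algebra of any quantum nilpotent algebra has this form. Jordan \cite{J} found the skew derivations of $\T$ for toric automorphisms and deduced an algorithm which, for a wider class of iterated Ore extensions $R$, finds either a quantum torus with quotient division algebra $\Fract(R)$ or a copy of the Weyl algebra in $\Fract(R)$. This leaves the question of how far the torus is determined by its division algebra, first up to isomorphism and then up to conjugacy. We shall answer both questions.

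The isomorphism problem has been solved in several cases: by Alev and Dumas \cite{AD} for the quantum plane away from roots of unity, by Panov \cite{Pan} and Richard \cite{Ri} for classes of single-parameter tori and for simple tori, and by Lorenz and Reichstein and Youssin for tensor products of quantum planes at roots of unity, see \cite{RY}. In Theorem~\ref{iso} we remove all restrictions: \emph{two quantum tori have isomorphic quotient division algebras if and only if they are isomorphic}.

The conjugacy problem is harder. For $n=2$, Artamonov and Cohn \cite{AC} described the endomorphisms of $\D$ up to conjugation by a formal series and asked whether the series must lie in $\D$. Fryer \cite{Fr} showed that it need not. Artamonov \cite{Art} gave a description in the same spirit for independent parameters and $n\geq3$. To our knowledge the conjugating series has not previously been shown to lie in $\D$ in that case, and no criterion has been given for general $Q$.

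Call a monomial \emph{mutable} if its multiplicative commutators with $x_1,\dots,x_n$ generate a subgroup of $\K^*$ of torsion-free rank at most one. We shall prove, in Corollary~\ref{rigid}, that \emph{every automorphism of $\D$ is the product of an inner automorphism and an automorphism of $\T$ if and only if no non-scalar monomial is mutable}. We refer to this as the \emph{rigid} case. It includes the case of independent parameters with $n\geq 3$, and it can occur with only two parameters. For an arbitrary simple quantum torus, Theorem~\ref{core} shows that, up to an inner automorphism, every endomorphism of $\D$ is monomial with coefficients in a division subalgebra determined by the mutable monomials. In the single-parameter case every monomial is mutable, and there we obtain no description of $\aut(\D)$.

In the rigid case we determine all finite-dimensional $\D$-bimodules (Theorem~\ref{bimod}). It follows that the dichotomy found in \cite{J} for toric automorphisms of $\T$ holds for every automorphism $\sigma$ of $\D$: \emph{either $\sigma$ is inner or every $\sigma$-derivation is inner}. Our last main result, Theorem~\ref{sub}, conjugates division subalgebras of $\D$ into monomial position, with no assumption of finite index. For independent parameters it gives the L\"uroth theorem stated in the abstract, see Corollary~\ref{luroth}.

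The rigidity proofs have a common plan. The problem is first solved by a formal series. A homological argument shows that, after a denominator has been cleared, the coefficients of the series satisfy many linear recurrences. These recurrences are then used to bound the support of the series. The formal step follows \cite{AC,Art}. Our use of initial ideals and commutative subtori is close to the geometric invariant of Brookes and Groves \cite{BG}, and Proposition~\ref{codim} uses a form of Gabber's purity argument, see \cite{Bj}. The homological algebra of $\D\otimes\D^{\op}$, with descent to subalgebras, has been used for other purposes by Yekutieli and Zhang \cite{YZ} and by Lauritzen and Thomsen \cite{LT}.

Section 2 contains notation and homological lemmas, and Section 3 solves the isomorphism problem. The bound on supports is proved in Section 4. It is applied to automorphisms in Section 5, to bimodules and skew derivations in Section 6, and to subalgebras in Section 7. Examples are given in Section 8, and Section 9 returns to iterated Ore extensions.

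\section{Preliminaries}
The field $\K$ is arbitrary. All homomorphisms and skew derivations are $\K$-linear, all subalgebras contain $\K$, and $\K$ acts centrally on all bimodules. The \emph{rank} of an abelian group is its torsion-free rank. A \emph{lattice} is a free abelian group of finite rank. For a sublattice $B$ of a lattice $L$, we put $B^{\sat}=L\cap\Q B$ and call $B$ \emph{saturated} if $B=B^{\sat}$.

\subsection{Quantum tori}
Let $L$ be a lattice with an alternating bicharacter $\lambda:L\times L\to\K^*$. The quantum torus $\T(L)$ has a basis $\{x^a:a\in L\}$ with
\[x^0=1,\qquad x^ax^b\in\K^*x^{a+b},\qquad x^ax^b=\lambda(a,b)x^bx^a.\]
A choice of basis for $L$ identifies it with an algebra $\mathcal O_Q((\K^*)^n)$. Its units are the non-zero scalar multiples of the $x^a$. Hence two quantum tori are isomorphic if and only if their lattices are isometric, and there is an exact sequence
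\[1\to\Hom(L,\K^*)\to\aut(\T(L))\to\aut(L,\lambda)\to1,\]
in which the kernel consists of the \emph{toric} automorphisms.

For a sublattice $B$, the set $\T(B)\setminus\{0\}$ is an Ore set in $\T(L)$. We write $\D(B)=\Fract(\T(B))$ and $B^\perp=\{a\in L:\lambda(a,B)=1\}$. The algebra $\T(L)$ is simple if and only if $L^\perp=0$ \cite[Proposition 1.3]{McP}.

\begin{defn}
An element $a\in L$ is \emph{$B$-mutable} if the group $\lambda(a,B)$ has rank at most one. We denote by $B^\natural$ the smallest saturated sublattice of $L$ that contains all $B$-mutable elements. Thus $B^\perp\subseteq B^\natural$. We call $L$ \emph{rigid} if $L^\natural=0$.
\end{defn}

From now on $L$ has rank $n\geq1$, $\T=\T(L)$ and $\D=\D(L)$.

\subsection{Series}
Fix a Euclidean norm on $\R\otimes L$ and an injective homomorphism $\chi_0:L\to\R$, and order $L$ by $\chi_0$. Let $\That$ be the algebra of formal series $F=\sum c_ax^a$ for which there exist $\varepsilon,c>0$ such that $\chi_0(a)\geq\varepsilon\|a\|-c$ for all $a\in\supp F$. Such a support has only finitely many elements below any given bound. For $F\neq0$, let $v(F)$ be the least element of $\supp F$. Limits are taken for the real valuation $\chi_0v$.

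Every non-zero series has the form $\kappa x^b(1+h)$, where $\kappa\in\K^*$ and $h$ is supported on the non-zero elements of a monoid $C_\varepsilon=\{a:\chi_0(a)\geq\varepsilon\|a\|\}$. The geometric series shows that $\That$ is a division algebra, so $\D\subseteq\That$. We write $\ct(F)$ for the coefficient of $x^0$, and $\That(B)$ for the division subalgebra of series supported on a sublattice $B$.

\begin{lemma}\label{series}
\begin{enumerate}
\item $\D\cap\That(B)=\D(B)$.
\item Let $E$ be a division subalgebra of $\That$, and let $e_1,\dots,e_m\in E$ be such that the $v(e_i)$ form a basis of $\Gamma=v(E^*)$. For $b\in\Gamma$, let $e^b$ be the product $e_1^{k_1}\cdots e_m^{k_m}$ with $v(e^b)=b$. Then each $r\in E^*$ is a convergent sum $\sum_{b\geq v(r)}c_be^b$ with $c_b\in\K$. If $\Gamma=L$ then $E$ is dense in $\That$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) If $d\in\That(B)$ and $pd=q$, where $p,q\in\T$ and $p\neq0$, compare components in a coset of $B$ that meets $\supp p$.

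(ii) Repeatedly cancel the lowest term of $r$ by a multiple of some $e^b$. For suitable $\varepsilon$ all remainders are supported on $\supp r+C_\varepsilon$, so they tend to $0$. If $\Gamma=L$ this applies to every $r\in\That$.
\end{proof}

\subsection{Grade}
Let $A$ be a Noetherian ring and let $M$ be a finitely generated $A$-module. The \emph{grade} of $M$ is $j(M)=\inf\{i:\Ext^i_A(M,A)\neq0\}$. If $M\neq0$ and $A$ has finite global dimension, then $j(M)$ is at most that dimension. If $j(M)\geq i$ there is a natural biduality map
\[\epsilon_i:M\to M^{[i]}:=\Ext^i_A(\Ext^i_A(M,A),A).\]
The modules $\Ext^i_A(M,A)$ and the maps $\epsilon_i$ commute with extension of scalars to a Noetherian ring that is flat over $A$ on both sides.

Quantum tori and their Ore localizations are Auslander regular \cite{Ek,ASZ}. We use two properties of Auslander regular rings, for which see \cite{Bj} or \cite{Lev}. First, $j(M)=\min(j(M'),j(M/M'))$ for every submodule $M'$. Secondly, if $j(M)\geq i$ then $\ker\epsilon_i$ is the largest submodule of $M$ of grade greater than $i$.

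\begin{lemma}\label{grade}
Let $M$ be a finitely generated module over a quantum torus $\T(P)$.
\begin{enumerate}
\item Let $\mathcal S$ be an Ore set such that $j(\mathcal S^{-1}M)\geq m$. For each $w\in M$ there exists $s\in\mathcal S$ with $j(\T(P)sw)\geq m$.
\item If $j(M)\geq m$ and $B$ is a sublattice of $P$ of corank less than $m$, then $M$ is a torsion $\T(B)$-module.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $M_i$ be the largest submodule of grade at least $i$. Then $M_i/M_{i+1}$ embeds in $M_i^{[i]}$, which localizes to $0$ if $i<m$. So $M/M_m$ is $\mathcal S$-torsion.

(ii) The localization of $\T(P)$ at $\T(B)\setminus\{0\}$ is an iterated skew Laurent extension of $\D(B^{\sat})$ in fewer than $m$ variables. Its global dimension is less than $m$ \cite[7.5.3]{McR}. The localized module has grade at least $m$, so it is $0$.
\end{proof}

\begin{lemma}\label{cohom}
Let $A$ be a crossed product of a division $\K$-algebra $\Delta$ by a lattice $\Lambda$, and let $X$ and $Y$ be $A$-modules. Suppose that $\dim_\Delta X<\infty$ and that $Y$ is a direct sum of $\Delta$-subspaces which are permuted freely by a sublattice $\Lambda'$ of rank $r$. Then $\Ext^i_A(X,Y)=0$ for $i<r$.
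\end{lemma}
\begin{proof}
The group $\Lambda$ acts on $\Hom_\Delta(X,Y)$ by conjugation, and $\Ext^i_A(X,Y)=H^i(\Lambda,\Hom_\Delta(X,Y))$. The module $\Hom_\Delta(X,Y)$ is free over $\K\Lambda'$, so, by the Koszul complex, its $\Lambda'$-cohomology vanishes in degrees below $r$. Now apply the Lyndon--Hochschild--Serre spectral sequence.
\end{proof}

\subsection{Bimodules}
Except in Section~\ref{supports}, $P$ will now denote $L\oplus L$ with the bicharacter
\[\lambda((a,a'),(b,b'))=\lambda(a,b)\lambda(a',b')^{-1}.\]
Thus $\T(P)=\T\otimes\T^{\op}$, and a $\T$-bimodule is a $\T(P)$-module with $x^{(a,a')}w=x^awx^{a'}$. We call a $\D$-bimodule $N$ \emph{finite} if it is finite-dimensional as a left $\D$-space. Its \emph{holonomic part} is the $\T$-subbimodule
\[N^h=\{w\in N:j(\T w\T)\geq n\},\]
where the grade is taken over $\T(P)$. For an endomorphism $\phi$ of $\D$, we write $\D_\phi$ for the finite bimodule $\D$ with right action through $\phi$.

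\begin{lemma}\label{holo}
If $N$ is finite and $w\in N$, then $fw\in N^h$ for some non-zero $f\in\T$.
\end{lemma}
\begin{proof}
The algebra $\D\otimes\T^{\op}$ is a localization of $\T(P)$ and a crossed product of $\D$ by $L$. By Lemma~\ref{cohom}, its module $\D w\T$ has grade at least $n$. Apply Lemma~\ref{grade}(i).
\end{proof}

\section{Isomorphisms of quotient division algebras}
For simple tori the following lemma is contained in \cite{Ri}.

\begin{lemma}\label{endo}
If an endomorphism $\psi$ of $L$ preserves $\lambda$ then $\psi(L)+L^\perp=L$.
\end{lemma}
\begin{proof}
Let $\Lambda\subseteq\K^*$ be generated by the values of $\lambda$. Define $\iota:L\to\Hom(L,\Lambda)$ by $\iota(a)=\lambda(a,-)$ and put $G=\iota(L)$. As $\psi^*\iota\psi=\iota$, we have $G\subseteq\psi^*G$. The chain of groups $(\psi^*)^iG$ therefore ascends, and it stabilizes at a finitely generated group $G_\infty$. On $G_\infty$ the map $\psi^*$ is surjective and hence bijective. Since $(\psi^*)^iG=G_\infty$ for large $i$, it follows that $G=G_\infty$. Thus $\iota\psi(L)=G$, and $\ker\iota=L^\perp$.
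\end{proof}

\begin{theorem}\label{iso}
Let $\T=\T(L)$ and $\T'=\T(L')$ be quantum tori over $\K$. Then $\Fract(\T)\simeq\Fract(\T')$ if and only if $\T\simeq\T'$. In terms of matrices, this holds if and only if $Q$ and $Q'$ have the same size $n$ and, for some $(a_{ij})\in GL_n(\Z)$,
\[q'_{ij}=\prod_{k,l}q_{kl}^{a_{ki}a_{lj}}\quad\text{for all }i,j.\]
\end{theorem}
\begin{proof}
The ring $\D\otimes\D^{\op}$ is a localization of $\D\otimes\T^{\op}$, so it has global dimension at most $n$. By Lemma~\ref{cohom}, its module $\D$ has grade at least $n$, and hence exactly $n$. Thus $n$ is an invariant of $\D$.

Let $\phi:\D(L')\to\D(L)$ be an isomorphism, so that $L'$ also has rank $n$, and put $\theta(b)=v(\phi(x^b))$. Comparison of lowest terms shows that $\theta:L'\to L$ is a homomorphism that preserves the bicharacters. Suppose that $\theta$ is injective. Then the $\phi(x^b)$ have distinct values, so $L=v(\D^*)=\theta(L')$ and $\theta$ is an isometry.

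Now suppose that $\theta$ is not injective. From $\phi^{-1}$ we obtain a similar map $\theta':L\to L'$. By Lemma~\ref{endo}, applied to $\theta\theta'$, the map $\theta$ induces a surjection from $L'$ to $G=L/L^\perp$. As $\theta(L')$ has rank less than $n$, the group $G$ can be generated by $n-1$ elements, so $\bigwedge^nG=0$. Two generating $n$-tuples of an abelian group are $GL_n(\Z)$-equivalent if their exterior products agree up to sign \cite[Section 2]{RY}. Hence there is an isomorphism $\alpha:L'\to L$ with $\alpha\equiv\theta\bmod L^\perp$, and this is an isometry. The converse is clear.
\end{proof}

\begin{cor}
Quantum tori that are Morita equivalent as $\K$-algebras are isomorphic.
\end{cor}
\begin{proof}
Morita equivalent Noetherian domains have isomorphic quotient division algebras.
\end{proof}

\section{Supports of eigenfunctionals}\label{supports}
In this section $P$ is any lattice with an alternating bicharacter $\lambda$. We fix an integer $m\geq1$ and an element $w$ of a $\T(P)$-module $M$ such that $j(\T(P)w)\geq m$. Let $J$ be the annihilator of $w$.

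\begin{notn}
Let $H$ be a saturated sublattice of $P$ for which $P/H$ has been made into a totally ordered group. Call $u\in P$ \emph{positive} if its image in $P/H$ is positive. Let $J_H$ be the left ideal of $\T(H)$ consisting of those $p$ such that $p+h\in J$ for some $h\in\T(P)$ supported on positive elements.
\end{notn}

\begin{lemma}\label{initial}
The module $\T(H)/J_H$ is $\T(B)$-torsion for every sublattice $B$ of corank less than $m$ in $H$. If $H$ has rank $m$ then $\T(H)/J_H$ is finite-dimensional.
\end{lemma}
\begin{proof}
Write $P=H\oplus C$. By Lemma~\ref{grade}(ii), $J$ contains a non-zero element $\sum_{c\in C}x^cf_c$ with $f_c\in\T(B)$. For the least $c$ with $f_c\neq0$, we have $f_c\in J_H$. The first statement follows by the Ore condition. If $H$ has rank $m$ then each $x^b$, $b\in H$, acts locally finitely on the cyclic module $\T(H)/J_H$. The second statement follows, because ordered monomials span $\T(H)$.
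\end{proof}

\begin{defn}
Let $I$ be a sublattice of $P$ with $\lambda(I,I)=1$. An \emph{$I$-eigenfunctional} on $M$ is a $\K$-linear map $\ell$ from $M$ to an extension field $\K'$ of $\K$ such that, for some homomorphism $\mu:\T(I)\to\K'$,
\[\ell(pw')=\mu(p)\ell(w')\quad\text{for all }p\in\T(I),\ w'\in M.\]
For $w'\in M$ and $u\in P$ we put
\[S(w')=\{u\in P:\ell(x^{-u}w')\neq0\},\qquad \mu_u(p)=\mu\big(x^{-u}p(x^{-u})^{-1}\big).\]
\end{defn}

\begin{prop}\label{bounded}
Suppose that $I$ has rank $m$ and that $\ell$ is an $I$-eigenfunctional. If some $\chi\in\Hom(P,\R)$ with kernel $I^{\sat}$ is bounded below on $S(w)$, then $S(w)$ is contained in finitely many cosets of $I^\natural$.
\end{prop}
\begin{proof}
Put $S=S(w)$, which we may assume is non-empty. It suffices to show that every $\eta\in\Hom(P,\Z)$ that vanishes on $I^\natural$ is bounded below on $S$. Note that $I^{\sat}\subseteq I^\natural$.

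For $0\leq s<\infty$, let $\chi_s=\chi+s\eta$ and $H_s=\ker\chi_s$, and order $P/H_s$ by $\chi_s$. Let $H_\infty=I^{\sat}$ and order $P/H_\infty$ lexicographically by $(\eta,\chi)$. As $H_s\cap\ker\eta=I^{\sat}$, either $H_s=I^{\sat}$ or $H_s=I^{\sat}\oplus\Z a$, where $\eta(a)\neq0$.

\emph{Step 1. For $0\leq s\leq\infty$, the ideal $\fa_s=J_{H_s}\cap\T(I)$ has finite codimension in $\T(I)$.}
If $H_s=I^{\sat}$ this follows from Lemma~\ref{initial}. Otherwise, by the same lemma, $U=\T(H_s)/J_{H_s}$ is $\T(B)$-torsion for every $B\subseteq H_s$ of rank two. Suppose that $\T(I)/\fa_s$ is infinite-dimensional. Then it has a non-maximal associated prime $\fp$, which is the annihilator in $\T(I)$ of some $y\in U$. Let $\tau$ be conjugation by $x^a$.

If the primes $\tau^i(\fp)$, $i\in\Z$, are distinct, then the sum of the modules $\T(I)x^{ia}y\simeq\T(I)/\tau^i(\fp)$ is direct. Choose $b\in I$ such that $x^b$ is transcendental over $\K$ modulo $\fp$. No non-zero element of $\T(\Z a+\Z b)$ annihilates $y$, which is a contradiction.

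So $\tau^i(\fp)=\fp$ for some $i>0$. As $\eta(a)\neq0$, the element $a$ is not $I$-mutable. Choose $b,b'\in I$ such that $\lambda(a,b)$ and $\lambda(a,b')$ are multiplicatively independent. The Laurent monomials in $x^b$ and $x^{b'}$ are eigenvectors for $\tau^i$ on $\T(I)/\fp$ with distinct eigenvalues, so they are linearly independent there. Hence no non-zero element of $\T(\Z b+\Z b')$ annihilates $y$, again a contradiction.

\emph{Step 2. A recurrence.}
Choose finitely many generators $p_i$ of $\fa_s$, and elements $h_i$, supported on elements that are positive for $s$, with $p_i+h_i\in J$. Let $A_s$ be the union of the supports of the $h_i$, and let $Z_s=\{u\in P:\mu_u(\fa_s)=0\}$. There are only finitely many homomorphisms $\T(I)/\fa_s\to\K'$, and $\mu_u=\mu_{u'}$ only if $u-u'\in I^\perp$. Hence $\eta$ is bounded on $Z_s$. The equations
\[\mu_u(p_i)\ell(x^{-u}w)+\ell(x^{-u}h_iw)=0\]
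show that
\begin{equation}\label{descent}
\text{if $u\in S\setminus Z_s$ then $u-u'\in S$ for some $u'\in A_s$.}
\end{equation}

\emph{Step 3. Continuation from $0$ to $\infty$.}
Each $s\in[0,\infty]$ has an open neighbourhood $V_s$ in $[0,\infty]$ such that $\chi_t>0$ on $A_s$ for every finite $t\in V_s$. Finitely many of these cover $[0,\infty]$. Let $c$ be a bound for $|\eta|$ on the corresponding sets $Z_s$.

Let $V_s$ belong to this cover and suppose that $\chi_t$ is bounded below on $S$ for one finite $t\in V_s$. Then repeated application of \eqref{descent} must terminate, so each element of $S$ is the sum of an element of $S\cap Z_s$ and finitely many elements of $A_s$. It follows that
\[\chi_t(u)\geq\inf\chi(S)-tc\quad\text{for all }u\in S\]
holds for every finite $t\in V_s$. As $\chi$ is bounded below on $S$ and $[0,\infty)$ is connected, the inequality holds for all $t\geq0$. Dividing by $t$ and letting $t\to\infty$, we obtain $\eta\geq-c$ on $S$.
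\end{proof}

\section{Automorphisms of the quotient division algebra}
\subsection{Conjugation by series}
Part (i) of the next lemma is a version of the normal forms in \cite{AC,Art}.

\begin{lemma}\label{formal}
Let $e_1,\dots,e_m\in\That^*$ be such that the elements $b_i=v(e_i)$ form a basis of a sublattice $\Gamma$ with $\Gamma^\perp=0$.
\begin{enumerate}
\item If $e_ie_j=\lambda(b_i,b_j)e_je_i$ for all $i,j$, then there exists $z\in\That^*$ such that $ze_iz^{-1}\in\K^*x^{b_i}$ for all $i$.
\item If the $e_i$ lie in a division subalgebra $E$ with $v(E^*)=\Gamma$, then there exists $z\in\That^*$ such that $zEz^{-1}\subseteq\That(\Gamma)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $B=0$ in (i) and let $B=\Gamma$ in (ii). Write $e_i=\kappa_ix^{b_i}(1+h_i)$, where $\supp h_i\subseteq C_\varepsilon\setminus\{0\}$. Suppose that some $h_i\notin\That(B)$. Let $a$ be the least element outside $B$ that occurs in the support of some $h_i$, and let $\alpha_i$ be the coefficient of $x^a$ in $h_i$.

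The coefficient of $x^{b_i+b_j+a}$ in $r=e_ie_j-\lambda(b_i,b_j)e_je_i$ is zero. In (i) this is clear. In (ii), Lemma~\ref{series}(ii) expresses $r$ as a sum of multiples of elements $e^b$ with $b>b_i+b_j$, and every exponent of $e^b$ outside $\Gamma$ is at least $b+a$. Products of terms of $h_i$ and $h_j$ do not contribute to this coefficient, by the minimality of $a$. Therefore
\[\alpha_i(1-\lambda(a,b_j))=\alpha_j(1-\lambda(a,b_i)).\]
As $a\notin\Gamma^\perp$, there exists $\beta\in\K$ such that $\alpha_i=\beta(1-\lambda(a,b_i))$ for all $i$. Replacing each $e_i$ by $(1+\beta x^a)e_i(1+\beta x^a)^{-1}$, and $E$ by the corresponding conjugate, removes the term in $x^a$ from each $h_i$. It does not alter lower terms and it keeps the supports in $C_\varepsilon$.

We now repeat this process. The exponents $a$ increase within $C_\varepsilon$, so the products of the conjugating elements converge to a series $z\in\That^*$, and $ze_iz^{-1}\in x^{b_i}\That(B)$. This proves (i), and (ii) follows by Lemma~\ref{series}(ii).
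\end{proof}

\begin{lemma}\label{untwist}
Let $B$ be a saturated sublattice of $L$ and let $y\in\That^*$. Suppose that, for some $g\in\D^*$, the series $gy$ is supported on finitely many cosets of $B$. Then $g$ can be chosen so that, for all $e\in\D$ and $b\in L$,
\[y^{-1}ey\in\That(B)x^b\quad\text{implies}\quad geg^{-1}\in\D(B)x^b.\]
\end{lemma}
\begin{proof}
The series supported on finitely many cosets form an $L/B$-graded domain. Fix a total order on the group $L/B$, and choose $g\in\D^*$ so that $gy$ has as few non-zero components as possible. Let $e\neq0$ and $b$ be as stated and put $g'=x^{-b}ge$. Then $g'y=x^{-b}(gy)(y^{-1}ey)$ has non-zero components in the same degrees as $gy$.

Write $pg'=qg$, where $p,q\in\T\setminus\{0\}$ have lowest components $p_0,q_0$. The equation $pg'y=qgy$ shows that $p_0$ and $q_0$ have the same degree, so that $d=p_0^{-1}q_0\in\D(B)$. It also shows that $g'y$ and $dgy$ have the same lowest component. By minimality $g'-dg=0$, whence $geg^{-1}\in\D(B)x^b$.
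\end{proof}

\subsection{Rigidity}
\begin{theorem}\label{core}
Suppose that $\T$ is simple and let $\phi$ be an endomorphism of $\D$. There exist $g\in\D^*$ and $\theta\in\aut(L,\lambda)$ such that
\[g\phi(x^b)g^{-1}\in\D(L^\natural)\,x^{\theta(b)}\quad\text{for all }b\in L.\]
\end{theorem}
\begin{proof}
The map $\theta(b)=v(\phi(x^b))$ preserves $\lambda$, so it is an automorphism of $L$ by Lemma~\ref{endo}. Composing $\phi$ on the right with an automorphism of $\T$, we may assume that $\theta=\id$. By Lemma~\ref{formal}(i), there exists $z\in\That^*$ such that $z\phi(x^b)z^{-1}\in\K^*x^b$ for all $b$.

Let $I=\{(b,-b):b\in L\}$ and define $\ell:\D_\phi\to\K$ by $\ell(d)=\ct(dz^{-1})$. The series $x^ad\phi(x^{a'})z^{-1}$ is equal to $x^a(dz^{-1})x^{a'}$ up to a non-zero scalar that is independent of $d$. Hence $\ell$ is an $I$-eigenfunctional and
\[S(d)=\{(a,a'):a+a'\in\supp(dz^{-1})\}.\]
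The map $\chi(a,a')=\chi_0(a+a')$ has kernel $I$ and is bounded below on $S(d)$. As $\lambda((a,a'),(b,-b))=\lambda(a+a',b)$, we have $I^\natural=\{(a,a'):a+a'\in L^\natural\}$.

By Lemma~\ref{holo} there exists a non-zero $d\in(\D_\phi)^h$. By Proposition~\ref{bounded}, $dz^{-1}$ is supported on finitely many cosets of $L^\natural$. The result follows from Lemma~\ref{untwist} with $y=z^{-1}$.
\end{proof}

\begin{cor}\label{rigid}
For any quantum torus $\T=\T(L)$, the following are equivalent:
\begin{enumerate}
\item $L$ is rigid;
\item every automorphism of $\D$ is the product of an inner automorphism and an automorphism of $\T$.
\end{enumerate}
When they hold, every endomorphism of $\D$ is an automorphism and the natural map $\Out(\T)\to\Out(\D)$ of outer automorphism groups is an isomorphism.
\end{cor}
\begin{proof}
If $L$ is rigid then $\T$ is simple and $\D(L^\natural)=\K$. By Theorem~\ref{core}, every endomorphism is a product as in (ii). If an automorphism of $\T$ is conjugation by $d\in\D^*$ then, taking lowest terms, it is conjugation by $x^{v(d)}$. This gives the statement on $\Out(\D)$.

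Suppose that $L$ is not rigid. If $n=1$ then $x_1\mapsto1+x_1$ shows that (ii) fails, so let $n\geq2$. A suitable multiple $a$ of a non-zero $L$-mutable element is such that $\lambda(a,L)$ is trivial or infinite cyclic. We can then write $L=L_1\oplus\Z b$, where $a\in L_1$ and $\lambda(a,L_1)=1$. As $1+x^a$ is central in $\D(L_1)$, there is an automorphism of $\D$ that fixes $\D(L_1)$ and sends $x^b$ to $(1+x^a)x^b$. This is the familiar mutation of a quantum torus. The lowest exponents of $(1+x^a)x^b$ for $\chi_0$ and for $-\chi_0$ are different, so this element is not conjugate to a unit of $\T$. Thus (ii) fails.
\end{proof}

\section{Bimodules and skew derivations}
Throughout this section $L$ is rigid.

\subsection{Monomial bimodules}
\begin{defn}
A \emph{graph} is a saturated sublattice $H$ of $P=L\oplus L$, of rank $n$, such that $H\cap(L\oplus0)=0$ and $\lambda(H,H)$ consists of roots of unity. A $\T$-bimodule is \emph{$H$-monomial} if it is isomorphic to $\T(P)\otimes_{\T(H)}U$ for a finite-dimensional $\T(H)$-module $U$.
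\end{defn}

For example, if $\alpha\in\aut(\T)$ induces $\theta$ on $L$, then the bimodule $\T_\alpha\subseteq\D_\alpha$ is monomial for the graph $\{(\theta(b),-b):b\in L\}$.

\begin{lemma}\label{graph}
Let $H$ be a graph and let $I\subseteq H$ be a sublattice of finite index such that $\lambda(I,H)=1$.
\begin{enumerate}
\item $H\cap(0\oplus L)=0$ and $I^\natural=H$. The group $P/H$ acts freely, by conjugation, on the maximal ideals of $\T(I)$.
\item A finitely generated $\T(P)$-module is $H$-monomial if and only if $\T(I)$ acts locally finitely on it. Such a module is graded by $P/H$ and is free over $\T$ on each side, with a finite homogeneous basis.
\item If $M$ is $H$-monomial and $M'$ is $H'$-monomial for a graph $H'\neq H$, then $\Ext^1_{\T(P)}(M,M')=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) There is a linear map $\theta$ on $\Q L$ such that $\Q H=\{(\theta(b),-b)\}$. It preserves the form $\bar\lambda$ with values in $\K^*\otimes\Q$ induced by $\lambda$. This form is non-degenerate, so $\theta$ is bijective. As
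\[\bar\lambda((a,a'),(\theta(b),-b))=\bar\lambda(a+\theta(a'),\theta(b)),\]
rigidity shows that $(a,a')$ is $I$-mutable if and only if $a+\theta(a')=0$. Thus $I^\natural=H$. If conjugation by $x^u$ fixes a maximal ideal $\fm$, then it has finite order on the field $\T(I)/\fm$. Hence $\lambda(u,I)$ is finite and $u\in H$.

(ii) Local finiteness is clearly necessary. A locally finite module is the direct sum of its $\fm$-primary components, and each is a $\T(H)$-module. By (i), it is induced from the sum $U$ of the components for a set of orbit representatives. Finite generation implies that $\dim_\K U<\infty$. The last statement holds because both copies of $L$ embed in $P/H$ with finite index.

(iii) Let $u\in H'\setminus H$. Then $\lambda(u,H\cap H')$ is finite, whereas $\lambda(u,H)$ has rank at least two by (i). So $H\cap H'$ has a complement in $H$ of rank at least two, and this permutes the homogeneous components of $M'$ freely. By Lemma~\ref{cohom}, $\Ext^1_{\T(P)}(M,M')=\Ext^1_{\T(H)}(U,M')=0$.
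\end{proof}

By (ii), the $H$-monomial bimodules are closed under subquotients and extensions.

\begin{prop}\label{simple}
If $N$ is a simple finite $\D$-bimodule, then $N^h$ is a simple $\T$-bimodule and is $H$-monomial for some graph $H$.
\end{prop}
\begin{proof}
By Lemma~\ref{holo}, $N^h\neq0$. Let $0\neq w\in N^h$, let $M=\T w\T$ and let $J$ be the annihilator of $w$ in $\T(P)$.

\emph{Step 1. There exists $\chi=(\chi_0,\chi')\in\Hom(P,\R)$ such that}
\begin{equation}\label{nontrivial}
w\notin\sum_{\chi(u)>0}\K x^uw.
\end{equation}
Choose a left basis $w_1,\dots,w_r$ of $N$ and put $\nu(\sum d_iw_i)=\min_i\chi_0v(d_i)$. Right multiplication by a fixed monomial is an invertible $\D$-linear map, so it changes $\nu$ by a bounded amount. Hence $F(b)=\nu(wx^b)$ is a Lipschitz function on $L$. For $0<\delta<1$, let $b_\delta$ minimize $F(b)+\delta\|b\|^2$, and put $\xi_\delta(b)=-2\delta\langle b_\delta,b\rangle$. Then
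\[F(b_\delta+b)\geq F(b_\delta)+\xi_\delta(b)-\delta\|b\|^2\quad\text{for all }b\in L.\]
The linear forms $\xi_\delta$ are therefore bounded, and they converge to some $\chi'$ along a sequence $\delta\to0$. Suppose that $w$ is a finite linear combination of elements $x^awx^{a'}$ with $\chi_0(a)+\chi'(a')>0$. Multiplying on the right by $x^{b_\delta}$, for small $\delta$ in the sequence, we obtain the contradiction
\[F(b_\delta)\geq\min\big(\chi_0(a)+F(b_\delta+a')\big)>F(b_\delta).\]

\emph{Step 2. $H=\ker\chi$ is a graph.}
Clearly $H\cap(L\oplus0)=0$. Order $P/H$ by $\chi$. By \eqref{nontrivial}, $\T(H)/J_H\neq0$. Lemma~\ref{initial}, with $B=0$, shows that the rank of $H$ cannot be less than $n$. So it is $n$, and $\T(H)/J_H$ is finite-dimensional. Taking determinants on this module, we see that $\lambda(H,H)$ consists of roots of unity. Choose $I$ as in Lemma~\ref{graph}.

\emph{Step 3. Construction of an eigenfunctional.}
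The ideal $\fa=J_H\cap\T(I)$ has finite codimension. As it is finitely generated, there is a finite set $A\subseteq P$, with $\chi>0$ on $A$, such that $\fa w\subseteq\sum_{u'\in A}\T(I)x^{u'}w$. Let $W$ be the $\T(I)$-module $M/\sum_{\chi(u)\geq1}\K x^uw$, which is non-zero by \eqref{nontrivial}. Write $w_u$ for the image of $x^uw$ in $W$, and $\fa_u=x^u\fa(x^u)^{-1}$. Then
\[\fa_uw_u\subseteq\sum_{u'\in A}\T(I)w_{u+u'},\qquad w_u=0\ \text{ if }\chi(u)\geq1.\]
As $\chi$ is bounded away from $0$ on $A$, descending induction on $\chi(u)$ shows that each $\T(I)w_u$ is finite-dimensional. So $W$ is the direct sum of its primary components. Let $W_\fm$ be a non-zero one. The same induction shows that $W_\fm$ is generated by the $\fm$-components of those $w_u$ for which $\fa_u\subseteq\fm$. By Lemma~\ref{graph}(i), these $u$ lie in finitely many cosets of $I$. Hence $W_\fm$ is finitely generated and maps onto $\K'=\T(I)/\fm$. The composite $\ell:M\to W_\fm\to\K'$ is a non-zero $I$-eigenfunctional, and $\chi>-1$ on $S(w)$.

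\emph{Step 4. Conclusion.}
By Proposition~\ref{bounded}, $S(w)$ lies in finitely many cosets of $H$. The same is then true of $S(w')$ for every $w'\in M$. The elements $w'$ with $S(w')=\emptyset$ form a proper submodule $M_0$. The ideal $\bigcap_{u\in S(w')}\ker\mu_u$ has finite codimension and sends $w'$ into $M_0$. By Lemma~\ref{graph}(ii), $M/M_0$ is $H$-monomial.

Let $M_1$ be any non-zero $\T$-subbimodule of $N$. Then $\D M_1\D=N$, so for each $w'\in N$ there are non-zero $f,g\in\T$ with $fw'g\in M_1$. Monomial bimodules are torsion-free on each side. It follows first that $M_0=0$, so that $M$ is $H$-monomial, and then that $M$ is simple. Thus every non-zero element of $N^h$ generates a simple bimodule. Any two non-zero subbimodules of $N$ intersect, so $N^h=M$.
\end{proof}

\begin{theorem}\label{bimod}
Suppose that $L$ is rigid. For every finite $\D$-bimodule $N$, the bimodule $N^h$ is a finite direct sum of monomial bimodules and $N=\D\otimes_\T N^h$. The functor $N\mapsto N^h$ is exact on finite bimodules.
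\end{theorem}
\begin{proof}
The equality $N=\D\otimes_\T N^h$ follows from Lemma~\ref{holo}. Let $N_1$ be a maximal subbimodule. The map $N^h\to(N/N_1)^h$ is non-zero and has kernel $N_1^h$. By Proposition~\ref{simple} it is surjective. By induction, $N^h$ has the same length as $N$, and its composition factors are monomial. The functor is left exact and preserves length, so it is exact. The decomposition follows from Lemma~\ref{graph}(iii).
\end{proof}

\subsection{Skew derivations}
For $\sigma\in\aut(\D)$, a \emph{$\sigma$-derivation} is a linear map $\delta$ with $\delta(rs)=\sigma(r)\delta(s)+\delta(r)s$. It is \emph{inner} if it has the form $\delta_d(r)=dr-\sigma(r)d$. If $\sigma(r)=g\alpha(r)g^{-1}$ for all $r$, then $\delta\mapsto g^{-1}\delta$ is a bijection from $\sigma$-derivations to $\alpha$-derivations that matches the inner ones.

\begin{cor}\label{skew}
Suppose that $L$ is rigid. If $\sigma\in\aut(\D)$ is not inner then every $\sigma$-derivation of $\D$ is inner. Every derivation of $\D$ is the sum of an inner derivation and a derivation $x^a\mapsto\eta(a)x^a$, for a unique $\eta\in\Hom(L,\K)$.
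\end{cor}
\begin{proof}
By Corollary~\ref{rigid} we may assume that $\sigma\in\aut(\T)$. Let $\delta$ be a $\sigma$-derivation, and let $N$ be the subbimodule $\D\oplus\D y$ of the Ore extension $\D[y;\sigma,\delta]$. The simple bimodule $\T_\sigma$ meets $(\D_\sigma)^h$, so the two are equal, and likewise $\D^h=\T$. Theorem~\ref{bimod} gives an exact sequence
\[0\to\T\to N^h\to\T_\sigma\to0.\]
Hence $y-d\in N^h$ for some $d\in\D$. For $r\in\T$,
\[(\delta-\delta_d)(r)=(y-d)r-\sigma(r)(y-d)\in N^h\cap\D=\T.\]
If $\sigma$ is not toric then the sequence splits, by Lemma~\ref{graph}(iii), and we can choose $d$ so that $\delta=\delta_d$. If $\sigma$ is toric we apply \cite[Section 4]{J} to the $\sigma$-derivation $\delta-\delta_d$ of $\T$. It is inner if $\sigma$ is not inner. If $\sigma=\id$ then, the centre of $\T$ being $\K$, it is the sum of an inner derivation and one of the form $x^a\mapsto\eta(a)x^a$. Uniqueness holds because $\ct\big((dx^a-x^ad)(x^a)^{-1}\big)=0$.
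\end{proof}

\section{Division subalgebras}
In this section $\lambda$ is again arbitrary, $E$ is a division subalgebra of $\D$, and $m$ is the rank of $\Gamma=v(E^*)$. We put
\[C=\D\otimes_E\D,\qquad I=\{(b,-b):b\in\Gamma\}\subseteq P.\]
The bimodule $C$ need not be finite, so we require a substitute for Lemma~\ref{holo}.

\begin{prop}\label{codim}
There exist non-zero $f,g\in\T$ such that $c=f\otimes g\in C$ satisfies $j(\T c\T)\geq m$. If $m=n$ then $\D$ is finite-dimensional over $E$ on each side.
\end{prop}
\begin{proof}
The Noetherian ring $\D^e=\D\otimes\D^{\op}$ is free on each side over $E^e=E\otimes E^{\op}$, so $E^e$ is Noetherian. Let $k$ be the grade of the $\D^e$-module $C=\D^e\otimes_{E^e}E$. Then $k$ is also the grade of the $E^e$-module $E$. The map $\epsilon_k$ is non-zero for $C$, and hence for $E$. As $E$ is a simple $E^e$-module, $\epsilon_k$ is injective for $E$, and hence for $C$.

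Put $A=\T(P)$. The ring $\D^e$ is the localization of $A$ at the non-zero elements $f\otimes g$. By Lemma~\ref{grade}(i), we can choose $c=f\otimes g$ so that $M=Ac$ has grade at least $k$. As $M$ embeds in its localization $C$, the map $\epsilon_k$ is injective for $M$. We must show that $k\geq m$.

Choose $e_i\in E$ such that the elements $b_i=v(e_i)$ form a basis of $\Gamma$. Write $fe_if^{-1}=p_i^{-1}p_i'$ and $g^{-1}e_ig=q_i'q_i^{-1}$, where $p_i,p_i',q_i,q_i'\in\T$. Then $p_i'cq_i=p_icq_i'$. By rational approximation to $\chi_0$, choose $\chi_1\in\Hom(L,\Z)$ so that, for each of these $4m$ elements $r$, the minimum of $\chi_1$ on $\supp r$ is attained only at $v(r)$. Put $\chi(a,a')=\chi_1(a+a')$. After multiplication by units, the relations become
\begin{equation}\label{relations}
(x^{(b_i,-b_i)}-\kappa_i)c\in\sum_{\chi(u)>0}\K x^uc,\qquad\kappa_i\in\K^*.
\end{equation}
The element $c$ does not lie in the space on the right, as we see by applying the multiplication map $C\to\D$ and comparing least values of $\chi_1$.

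Let $t$ be a central indeterminate. Let $\tilde A\subseteq A[t^{\pm1}]$ be generated by $t$ and the elements $t^{-\chi(u)}x^u$, so that $\tilde A\simeq A[t]$, and let $\tilde M=\tilde Ac\subseteq M[t^{\pm1}]$. By the last remark, $\bar M=\tilde M/t\tilde M$ is non-zero. By \eqref{relations}, $\bar M$ is a quotient of $A\otimes_{\T(I)}U$ for a one-dimensional $\T(I)$-module $U$. By Lemma~\ref{cohom} its grade over $A$ is at least $m$. By the change of rings theorem of Rees, its grade over $\tilde A$ is at least $m+1$.

Suppose that $k<m$. The long exact sequence for $0\to\tilde M\xrightarrow{t}\tilde M\to\bar M\to0$ shows that $t$ acts bijectively on $\Ext^i_{\tilde A}(\tilde M,\tilde A)$ for $i\leq k$. These modules are therefore unchanged when $t$ is inverted, so they vanish for $i<k$. The map $\epsilon_k:\tilde M\to\tilde M^{[k]}$ is injective, because it is so after inverting $t$. But $t$ acts bijectively on the Noetherian module $\tilde M^{[k]}$, so the chain $\tilde M\subseteq t^{-1}\tilde M\subseteq\cdots$ stabilizes. This gives $\bar M=0$, a contradiction. Hence $k\geq m$.

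Finally let $m=n$. By Lemma~\ref{grade}(ii), $M$ is $\T(L\oplus\Z b)$-torsion for every non-zero $b\in L$. So right multiplication by each $x^b$ is locally finite on the left $\D$-space $\D c\T$, which is therefore finite-dimensional. Right multiplication by a non-zero element of $\T$ is then bijective on this space, so $\D c\T=\D c\D=C$. Thus $\D$ has finite left dimension over $E$. The other side is similar.
\end{proof}

\begin{theorem}\label{sub}
Let $E$ be a division subalgebra of $\D$ and let $\Gamma=v(E^*)$.
\begin{enumerate}
\item If $\Gamma^\perp=0$ then $E$ is conjugate in $\D$ to a subalgebra of $\D((\Gamma+\Gamma^\natural)^{\sat})$.
\item If $\Gamma^\natural=0$ then $E$ is conjugate in $\D$ to the fixed ring $\D(\Gamma)^G$, where $G$ is a finite group of automorphisms of $\D(\Gamma)$ that acts faithfully on the value group $\Gamma$.
\end{enumerate}
\end{theorem}
\begin{proof}
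In both cases $\Gamma^\perp=0$. By Lemma~\ref{formal}(ii), choose $z\in\That^*$ with $zEz^{-1}\subseteq\That(\Gamma)$. Let $\pi:\That\to\That(\Gamma)$ delete the terms with exponents outside $\Gamma$. As $\pi$ is a map of $\That(\Gamma)$-bimodules, the formula
\[\ell(d\otimes d')=\ct\big(\pi(dz^{-1})\pi(zd')\big)\]
defines an $I$-eigenfunctional on $C$. For $c=f\otimes g$ as in Proposition~\ref{codim},
\[S(c)\subseteq\big(\supp(fz^{-1})\times\supp(zg)\big)+I.\]
Choose $\xi\in\Hom(L,\R)$, with kernel $\Gamma^{\sat}$ and with $\xi(L)\cap\chi_0(L)=0$, so small that $\chi_0+\xi$ is bounded below on $\supp(fz^{-1})$. This is possible by the growth condition in the definition of $\That$. Then $\chi(a,a')=\chi_0(a+a')+\xi(a)$ has kernel $I^{\sat}$ and is bounded below on $S(c)$. By Proposition~\ref{bounded}, $S(c)$ lies in finitely many cosets of $I^\natural=\{(a,a'):a+a'\in\Gamma^\natural\}$.

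Fix $a'$ such that $\beta=\pi(zgx^{-a'})\neq0$ and put $y=z^{-1}\beta$. Then $y^{-1}Ey\subseteq\That(\Gamma)$ and
\[\ell(x^{-a}cx^{-a'})=\ct(x^{-a}fy)\quad\text{for all }a\in L.\]
Hence $fy$ is supported on finitely many cosets of $\Gamma^\natural$, and (i) follows from Lemma~\ref{untwist}.

In (ii) we obtain $fy\in\T$. So $y\in\D$ and, by Lemma~\ref{series}(i), $y^{-1}Ey\subseteq\D(\Gamma)$. Conjugation does not change values and $\Gamma$ is rigid. We may therefore assume that $\Gamma=L$ and that $L$ is rigid. By Corollary~\ref{rigid}, $\aut(\D)$ then acts on the value group $L$. By Lemma~\ref{series}(ii), $E$ is dense in $\D$.

By Proposition~\ref{codim} and Theorem~\ref{bimod}, $C$ is a direct sum, over finitely many distinct graphs $H$, of non-zero $\D$-bimodules $C_H=\D\otimes_\T M_H$, where $M_H$ is $H$-monomial. The component $w$ of $1\otimes1$ in $C_H$ generates $C_H$ and commutes with $E$. We claim that $C_H=\D w$.

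Embed $P/H$ in $\R$ by the homomorphism that restricts to $\chi_0$ on the second copy of $L$. Its restrictions to the two copies of $L$ define real valuations $\nu_1$ and $\nu_2=\chi_0v$ on $\D$. The least degree function $\nu$ on the graded module $M_H$ extends to $C_H$, with
\[\nu(dw'd')=\nu_1(d)+\nu(w')+\nu_2(d').\]
For a homogeneous left basis $(w_i)$ we have $\nu(\sum d_iw_i)=\min(\nu_1(d_i)+\nu(w_i))$, so every left subspace of $C_H$ is closed for $\nu$. Given $d\in\D$, choose $e_i\in E$ with $\nu_2(d-e_i)\to\infty$. Then $e_iw=we_i$ tends to $wd$, so $wd\in\D w$. This proves the claim.

Thus $wd=\sigma_H(d)w$ for an endomorphism $\sigma_H$ that fixes $E$, and $\sigma_H$ is an automorphism by Corollary~\ref{rigid}. The action of $\sigma_H$ on $L$ determines $H$, so these actions are distinct. Let $G$ be the group of all automorphisms that fix $E$. For $\sigma\in G$, the bimodule $\D_\sigma$ is a quotient of $C$, so it is isomorphic to some $C_H$. Then $\sigma$ and $\sigma_H$ differ by conjugation by an element that centralizes $E$. By density this element is central, so $\sigma=\sigma_H$. Hence $G$ is finite and acts faithfully on $L$. The isomorphism $C\to\bigoplus_{\sigma\in G}\D_\sigma$, $d\otimes d'\mapsto(d\sigma(d'))_\sigma$, factors through $\D\otimes_{\D^G}\D$. So $\D$ has the same left dimension over $E$ as over $\D^G$, and $E=\D^G$.
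\end{proof}

By an \emph{inversion} of $\D(\Gamma)$ we mean an automorphism of the form $y_i\mapsto y_i^{-1}$, where $y_1,\dots,y_m$ are units of $\T(\Gamma)$ whose exponents form a basis of $\Gamma$.

\begin{cor}\label{luroth}
Suppose that $\K$ is algebraically closed and that the parameters are independent. Let $E$ be any division subalgebra of $\D$, and let $m$ be the rank of $\Gamma=v(E^*)$.
\begin{enumerate}
\item If $m\leq1$ then $E$ is commutative.
\item If $m=2$ then $E$ is conjugate to a subalgebra of finite index in $\D(\Gamma^{\sat})$, which is the quotient division algebra of a quantum plane.
\item If $m\geq3$ then $E$ is conjugate either to $\D(\Gamma)$ or to the fixed ring of an inversion of $\D(\Gamma)$.
\end{enumerate}
\end{cor}
\begin{proof}
Part (i) follows from Lemma~\ref{series}(ii). By independence, $\lambda$ embeds $\bigwedge^2L$ in $\K^*$. So, for $a\neq0$, the rank of $\lambda(a,\Gamma)$ is $m-1$ if $a\in\Gamma^{\sat}$ and is $m$ otherwise. If $m=2$ then $\Gamma^\perp=0$ and $\Gamma^\natural=\Gamma^{\sat}$, and (ii) follows from Theorem~\ref{sub}(i) and Proposition~\ref{codim}.

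If $m\geq3$ then $\Gamma^\natural=0$ and Theorem~\ref{sub}(ii) applies. An isometry of $\Gamma$ acts trivially on $\bigwedge^2\Gamma$. It therefore preserves every plane, and hence every line, so it is $\pm1$. Suppose that $G=\{1,\sigma\}$ is non-trivial. By Corollary~\ref{rigid}, and after rescaling the generators, $\sigma(r)=d\tau(r)d^{-1}$ for an inversion $\tau$ and some $d\in\D(\Gamma)^*$. As $\sigma^2=1$, the element $d\tau(d)$ is central in $\D(\Gamma)$. Every non-zero central element has value $0$, so the centre is $\K$. Rescaling $d$, we may assume that $d\tau(d)=1$. Choose $s\in\D(\Gamma)$ with $e=s+d\tau(s)\neq0$. Then $d=e\tau(e)^{-1}$, so $\D(\Gamma)^\sigma=e\D(\Gamma)^\tau e^{-1}$.
\end{proof}

We do not classify the subalgebras that occur in (ii). To do so would be to solve the L\"uroth problem for the quantum plane.

\section{Examples}
\begin{example}
Let $n\geq3$ and let the parameters be independent. As in the last proof, $L$ is rigid and $\aut(L,\lambda)=\{\pm1\}$. Over any field, the endomorphisms of $\D$ are therefore precisely the automorphisms
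\[x_i\mapsto\kappa_i\,g\,x_i^{\epsilon}g^{-1}\qquad(\kappa_i\in\K^*,\ g\in\D^*,\ \epsilon=\pm1).\]
Modulo inner derivations, the derivations of $\D$ form an $n$-dimensional space.
\end{example}

\begin{example}
Let $p,q\in\K^*$ be multiplicatively independent, let $O=\Z[\sqrt2]$ and let $L=O^2$, so that $n=4$. Put $\lambda(a,b)=p^rq^s$, where $\det(a,b)=r+s\sqrt2$. For $a\neq0$, the set $\det(a,L)$ is a non-zero ideal of $O$, so $L$ is rigid. An isometry preserves $\det$ and is therefore $O$-linear. By Corollary~\ref{rigid}, $\Out(\D)$ has a normal subgroup $(\K^*)^4/\Z^4$ with quotient the Hilbert modular group $SL_2(O)$.
\end{example}

\begin{example}
Let $n\geq3$, let $q_{12},\dots,q_{1n}$ be multiplicatively independent, and let $q_{ij}=1$ for $i,j\geq2$. Then $\T$ is simple but $L$ is not rigid, and $\D(L^\natural)$ is the field $F=\K(x_2,\dots,x_n)$. By Theorem~\ref{core}, an endomorphism $\phi$ of $\D$ can be adjusted by an inner automorphism so that $\phi(F)\subseteq F$ and $\phi(x_1)=fx_1^\epsilon$, where $f\in F^*$ and $\epsilon=\pm1$. For $i\geq2$, the element $\phi(x_i)x_i^{-\epsilon}$ is then central, and hence a scalar. So $\aut(\D)$ is generated by the inner automorphisms, the automorphisms of $\T$, and the maps $x_1\mapsto fx_1$ that fix $F$.
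\end{example}

\begin{example}
If $n=2$ then $L^\natural=L$. Here, in characteristic zero and away from roots of unity, $\D$ has endomorphisms that are not surjective \cite{Fr}. Thus simplicity of $\T$ cannot replace rigidity in the last statement of Corollary~\ref{rigid}.
\end{example}

\section{Application to iterated Ore extensions}
Consider the algebras $R=\K[x_1][x_2;\sigma_2,\delta_2]\dots[x_n;\sigma_n,\delta_n]$ in which each $\sigma_i$ is an automorphism that multiplies each of $x_1,\dots,x_{i-1}$ by a scalar. The algorithm of \cite[Section 8]{J} produces either a quantum torus $\T_R$ with $R\subseteq\T_R\subseteq\Fract(R)$, or elements $a,b\in\Fract(R)$ with $ab-ba=1$. In \cite{J} the two outcomes are noted to be mutually exclusive in characteristic zero.

\begin{cor}
Let $\K$ be any field. The two outcomes are mutually exclusive. In the first, the isomorphism class of $\T_R$ is independent of the presentation of $R$. If $R$ and $R'$ both have this outcome, then $\Fract(R)\simeq\Fract(R')$ if and only if $\T_R\simeq\T_{R'}$.
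\end{cor}
\begin{proof}
For $a,b\in\That$ we have $\ct(ab)=\ct(ba)$, whereas $\ct(1)=1$. So $ab-ba=1$ has no solution in the quotient division algebra of a quantum torus. The remaining statements follow from Theorem~\ref{iso}.
\end{proof}

In particular, quantum nilpotent algebras are classified up to birational equivalence by the $GL_n(\Z)$-class of the parameter matrix of the quantum torus constructed in \cite{Cau}.

\end{document}
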